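\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title{Soliton resolution for all finite-charge solutions of the massive Thirring model and stability of its zero-energy solitary wave}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $L^2$ solution of the massive Thirring model resolves, as $t\to\infty$, into solitary waves, their bound states, and radiation which tends to zero uniformly on intervals of unit length. No smallness, smoothness, weighted decay, symmetry, or spectral condition is imposed. We also prove that the algebraic solitary wave, at which the energy vanishes, is orbitally stable in $L^2$. The same method gives soliton resolution for all $L^2$ solutions of the focusing cubic Schr\"odinger equation on the line.
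\end{abstract}

\section{Introduction}

Nonlinear Dirac equations, such as the massive Thirring model (MTM) \cite{Thi58} and the Soler model \cite{Sol70}, serve as classical models of extended particles. This interpretation raises two questions. Are the solitary waves stable? Does an arbitrary field eventually break up into solitary waves and radiation? Since the energy of a spinor field is unbounded below, the usual variational arguments answer neither.

Most of what is known concerns the linearized equation. Berkolaiko, Comech, and Sukhtayev \cite{BCS15} showed that eigenvalues collide at the origin when $dQ/d\omega=0$ or when the energy $E$ vanishes. They linked the second condition to an instability in which the wave starts to accelerate. For the generalized MTM with nonlinearity of order $2k+1$, they found numerically a wave of zero energy for $k\ne1$, whose frequency tends to the lower edge of the spectral gap as $k\to1$. See \cite{BC19} for the spectral theory and \cite{JKC26} for recent computations. On the nonlinear side, asymptotic stability under spectral and symmetry assumptions is proved in \cite{CPS17}, and global attraction to solitary waves for a mean field interaction in \cite{KK10}.

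More is known for the original cubic MTM, which is integrable \cite{KM77} and globally well-posed in $L^2$ \cite{Can11}. Its exponentially decaying solitary waves are orbitally stable \cite{PS14,CPS16}. Small localized solutions are described in \cite{CL18}. Soliton resolution was obtained by He, Liu, and Qu \cite{HLQ23} for generic data in a weighted Sobolev space, by the inverse scattering transform (see also \cite{PS19}). That method needs a regular reflection coefficient, finitely many eigenvalues, and no spectral singularities. A general field of finite charge has none of these properties. The cited results also leave out the wave at the edge of the gap, which decays like $1/|x|$ and is the zero-energy wave of the cubic model. Its stability has been a long-standing question \cite{KPR06,HHP24}.

In the present paper we prove soliton resolution for \emph{every} solution of MTM with finite charge (Theorem~\ref{main}). We then show that the zero-energy wave is orbitally stable (Theorem~\ref{stab}) and that $H^1$ solutions of any size stay bounded in $H^1$. The argument also gives soliton resolution in $L^2$ for the focusing cubic nonlinear Schr\"odinger equation (NLS), see Theorem~\ref{nls}. The corresponding result of \cite{BJM18} is for generic data in a weighted space. To our knowledge, resolution for all $L^2$ data was not known for either equation.

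Several ingredients have predecessors. Reflectionless limits of spatial translates appear in the work of Breimesser, Pearson, and Remling \cite{BP00,Rem11}. Scattering data of square summable potentials are treated by Hardy space methods in \cite{TT12}. Killip and Vi\c{s}an \cite{KV22} factorized the transmission coefficient along a profile decomposition to prove the stability of KdV multisolitons. Our use of the trace formula to exclude concentration at small scales is modeled on the work on the derivative NLS in \cite{BP22,HKV23}. The B\"acklund transformation was applied to stability in MTM in \cite{CPS16}. The Wronskian in Lemma~\ref{profile} is the classical device of Nevanlinna theory.

Informally, the proof goes as follows. To each field we attach a conserved positive measure, which distributes the charge over the spectral parameter. This measure is additive over distant parts of the field. We then apply potential theory to the transfer matrix of the Lax pair between two points with a large separation in time. It shows that each part of the measure, however rough, travels at its own velocity. Whatever remains visible near a ray $x=ct$ therefore has its measure on a single segment. A Wronskian removes the last possible piece of radiation, an atom at the end of this segment, and only solitons are left. The inverse scattering problem is never solved.

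\section{Main results}

We write MTM with unit mass in terms of the chiral components $\psi=(u,v)$:
\begin{equation}\label{mtm}
i(u_t+u_x)+v+|v|^2u=0,\qquad i(v_t-v_x)+u+|u|^2v=0 .
\end{equation}
By \cite{Can11}, each $\psi(0)\in L^2(\R,\C^2)$ generates a solution in $C(\R,L^2)$, the maps $\psi(0)\mapsto\psi(t)$ are continuous, Sobolev regularity persists, and the charge $Q=\|\psi\|^2$ is conserved. Here $\|\cdot\|$ is the $L^2$ norm. By the finite speed of propagation, data in $C_c^\infty$ stay in $C_c^\infty$. We put
\[
\|\psi\|_{\ul}=\sup_y\|\psi\|_{L^2(y,y+1)} .
\]

The spectral parameter $\zeta=s+i\gamma$ ranges over the strip $\Sigma=\{0\le\gamma\le\pi\}$, with interior $\Sigma^\circ$. For $0<\gamma\le\pi$, let
\begin{equation}\label{sw}
\phi_\zeta(x)=ie^{ix\cos\gamma\sinh s}
\Big(e^{s/2}U_\gamma(x\cosh s),\ -e^{-s/2}\,\overline{U_\gamma(x\cosh s)}\Big),
\end{equation}
where
\[
U_\gamma(x)=\frac{\sin\gamma}{\cosh(x\sin\gamma-i\gamma/2)}\quad(\gamma<\pi),
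\qquad U_\pi(x)=\frac{2}{1-2ix}.
\]
This is the profile of a solitary wave with velocity $\tanh s$ and charge $4\gamma$. In its rest frame it has frequency $\omega=\cos\gamma$ and energy $4\sin\gamma$.

Equation \eqref{mtm} is the compatibility condition of $\Phi_x=L\Phi$, $\Phi_t=M\Phi$, with
\begin{align*}
L&=\tfrac i2(d-\sinh\zeta)\sigma_3+\tfrac i2(\lambda[u]-\lambda^{-1}[v]),\\
M&=\tfrac i2(\cosh\zeta-\tfrac12|\psi|^2)\sigma_3-\tfrac i2(\lambda[u]+\lambda^{-1}[v]).
\end{align*}
Above, $\lambda=e^{\zeta/2}$, $d=\frac12(|u|^2-|v|^2)$, and
$[u]=\left(\begin{smallmatrix}0&\bar u\\u&0\end{smallmatrix}\right)$.
Both matrices lie in $\mathfrak{su}(2)$ on the lower edge $\gamma=0$ and in $\mathfrak{su}(1,1)$ on the upper edge $\gamma=\pi$. From now on $k=\sinh\zeta$.

Let $\psi$ have compact support, and let $\Phi$ be the solution of $\Phi_x=L\Phi$ equal to $e^{-ikx/2}e_1$ to the left of the support. To the right of the support one has $\Phi_1=a(\zeta)e^{-ikx/2}$, with $a=a[\psi]$ entire.

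Now let $\psi\in L^2$ be the limit of compactly supported $\psi_n$. Lemma~\ref{ext} shows that the zeros of $a[\psi_n]$ converge, locally in $\{0<\gamma\le\pi\}$ and with multiplicities, to a multiset $Z[\psi]=\{\zeta_j\}$ which depends only on $\psi$. We call its points \emph{eigenvalues}, and those with $\gamma_j=\pi$ \emph{algebraic}. They are conserved by the flow, and
\[
Q_{\rad}[\psi]:=Q-4\sum_j\gamma_j\ge0 .
\]
A \emph{multisoliton} is a field with $Q_{\rad}=0$. By Lemma~\ref{back}, multisolitons with one eigenvalue are the waves \eqref{sw}, and those with finitely many are obtained from zero by B\"acklund transformations. A \emph{bound state with velocity $c$} is a nonzero multisoliton such that $\tanh s_j=c$ for all $j$ and all non-algebraic eigenvalues are simple. Solitary waves and breathers are examples.

\begin{theorem}[Soliton resolution]\label{main}
Let $\psi$ solve \eqref{mtm} with $\psi(0)\in L^2$. Put $Z=Z[\psi(0)]$ and $Q_{\rad}=Q_{\rad}[\psi(0)]$. For every $\varepsilon>0$ and every sufficiently large $t$ there are finitely many bound states $\Psi_1,\dots,\Psi_J$, depending on $t$, with velocities $c_1,\dots,c_J$, such that
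\[
\psi(t)=\Psi_1+\dots+\Psi_J+r
\]
and the following holds.
\begin{enumerate}
\item[(i)] $\|r\|_{\ul}<\varepsilon$ and $\big|\,\|r\|^2-Q_{\rad}\big|<\varepsilon$.
\item[(ii)] The multisets $Z[\Psi_j]$ are disjoint parts of $Z$. The sum of $\gamma$ over the rest of $Z$ is less than $\varepsilon$.
\item[(iii)] There are intervals $I_j\subset\{|x-c_jt|<\varepsilon t\}$, at mutual distances larger than $1/\varepsilon$, with $\sum_j\|\Psi_j\|_{L^2(\R\setminus I_j)}<\varepsilon$.
\end{enumerate}
\end{theorem}

In particular, $\|\psi(t)\|_{\ul}\to0$ when $Z$ is empty. If every bound state allowed by (ii) has a single eigenvalue, we may let $\varepsilon\to0$ slowly and obtain the familiar form of the statement.

\begin{corollary}\label{cor}
Suppose that different points of $Z$ have different real parts and that the algebraic eigenvalues are simple. Then
\[
\psi(t)=\sum_{j\in\mathcal J(t)}e^{i\alpha_j(t)}\phi_{\zeta_j}(\cdot-x_j(t))+r(t),
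\]
where the finite sets $\mathcal J(t)$ eventually contain every index, and
\[
x_j(t)/t\to\tanh s_j,\quad |x_i(t)-x_j(t)|\to\infty\ (i\ne j),\quad
\|r(t)\|_{\ul}\to0,\quad \|r(t)\|^2\to Q_{\rad}.
\]
\end{corollary}

The rest of this section contains the proof of Theorem~\ref{main}.

\subsection*{Jost solutions and the transfer matrix}

Let $T(x,y)$ solve $\p_xT=LT$, $T(y,y)=I$, and put $S(x,y)=e^{ik(x-y)/2}T(x,y)$ for $y\le x$. With $p=L_{12}$ and $q=L_{21}$, the columns of $S$ satisfy
\begin{equation}\label{jost}
f_1'=\tfrac i2df_1+pf_2,\qquad f_2'=(ik-\tfrac i2d)f_2+qf_1 .
\end{equation}
Let $\zeta$ lie in a compact subset of $\Sigma^\circ$, so that $\Im k$ has a positive lower bound. If $\|\psi\|_{L^2(y,x)}$ is small, iteration in $L^\infty\times(L^2\cap L^\infty)$ gives
\begin{equation}\label{small}
S(x,y)=\operatorname{diag}(1,e^{ik(x-y)})+O(\|\psi\|_{L^2(y,x)}),
\end{equation}
with Lipschitz dependence on $\psi$. Cutting the line into finitely many such intervals, we see that $S$ is bounded and Lipschitz on bounded subsets of $L^2$, uniformly in $x,y$. Hence
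\[
f(x)=S(x,-\infty)e_1,\qquad g(x)=e_1^TS(+\infty,x),\qquad a=g(x)f(x)
\]
exist for all $\psi\in L^2$, are holomorphic in $\Sigma^\circ$, and are continuous in $\psi$. One has $f(-\infty)=e_1$, $f(+\infty)=ae_1$, $g(+\infty)=e_1^T$, and
\[
f_1(x)=a[\psi1_{<x}],\qquad g_1(x)=a[\psi1_{>x}].
\]
Put $g^\perp=(-g_2,g_1)^T$ and $f^\perp=(-f_2,f_1)$. Then $e^{-ikx/2}f$ and $e^{ikx/2}g^\perp$ solve $\Phi_x=L\Phi$ and have determinant $a$.

Consider a $C_c^\infty$ solution of \eqref{mtm}. For $X=(t,x)$ let
\[
\theta(X)=x\sinh\zeta-t\cosh\zeta,\qquad
\Im\theta=\sin\gamma\,(x\cosh s-t\sinh s).
\]
The vectors $e^{-i\theta/2}f$ and $e^{i\theta/2}g^\perp$ solve both Lax equations, since they do so to the left and to the right of the support, respectively. Thus $a$ is conserved. Let $T(X,X_0)$ be the solution of both equations with $T(X_0,X_0)=I$. It is entire in $\zeta$. Expressing it through the two solutions gives
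\begin{equation}\label{key}
a\,e^{i\theta/2}T(X,X_0)=f\,g^0+e^{i\theta}g^\perp f^{0\perp},
\qquad g^0=g\,e^{i\theta/2}T(X,X_0).
\end{equation}
Here $\theta=\theta(X-X_0)$, the vectors $f,g$ are taken at $X$, and $f^0,g^0$ at $X_0$.

\subsection*{The spectral measure and the trace formula}

Let $F$ be entire, with $|F|\le1$ on the lower edge and $|F|\ge1$ on the upper edge. We define positive measures on $\Sigma$ and on $\R$ by
\[
\mu=\sum_{\zeta_j\in\Sigma,\ F(\zeta_j)=0}4\gamma_j\delta_{\zeta_j}-\frac2\pi\log|F(s)|\,ds,
\qquad
\nu=\frac2\pi\log|F(s+i\pi)|\,ds .
\]
We regard $\rho=(\mu,\nu)$ as one measure on the disjoint union $\Sigma\sqcup\R$. Let $h=\log|F|$, and let $A(s)$ be a continuous argument of $F(s+i\pi)$. Green's formula and the Cauchy--Riemann equations give, for $\varphi$ smooth and compactly supported in the closed strip,
\begin{equation}\label{green}
\int\varphi\,d\mu+\int\p_\gamma(\gamma\varphi)\big|_{\gamma=\pi}d\nu
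=\frac2\pi\iint_\Sigma h\,\Delta(\gamma\varphi)+2\int A\,\p_s\varphi\big|_{\gamma=\pi}ds .
\end{equation}

A zero which reaches the upper edge in a limit disappears from $h$ but still carries the mass $4\pi$. The function $A$ keeps track of such zeros.

\begin{lemma}\label{rigid}
Let $I$ be an open interval. Suppose that signed measures $\mu,\nu$ and a distribution $A$ satisfy \eqref{green} over $s\in I$ with $h=0$. Suppose also that, on the upper edge, $\mu$ is a locally finite sum of atoms with masses in $4\pi\Z$. Then $\nu=0$, $\mu$ is carried by the upper edge, and $\mu=-2A'$. In particular, $\rho=0$ if $|A|\le\pi/2$.
\end{lemma}

\begin{proof}
Test functions supported in $\{\gamma<\pi\}$ show that $\mu$ vanishes there. The traces of $\varphi$ and $\p_\gamma\varphi$ on the upper edge are independent, so $\nu=0$ and $\mu=-2A'$. Thus $A$ is a step function with jumps in $2\pi\Z$.
\end{proof}

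For compactly supported $\psi$ we apply these definitions to $F=a$ and write $\rho[\psi]$. We fix the branch $A[\psi]$ by requiring that $A[\psi1_{<x}]$ be continuous in $x$ and vanish for $x\ll0$. Cut $\psi$ at some point into its left and right parts $\psi_-,\psi_+$. On the upper edge,
\[
a=g_1f_1\Big(1+\frac{g_2f_2}{g_1f_1}\Big),\qquad
|f_1|^2-|f_2|^2=|g_1|^2-|g_2|^2=1 .
\]
Switching on $\psi_+$ gradually, we obtain there
\begin{equation}\label{glue}
\big|A[\psi]-A[\psi_-]-A[\psi_+]\big|\le\frac\pi2\big(1-|a[\psi_-]|^{-2}\big)^{1/2}\le\frac\pi2 .
\end{equation}

Let $\psi$ be a compactly supported step function. As $s\to\pm\infty$, the eigenvectors of $L$ are $e_j+O(e^{-|s|/2})$, and its first eigenvalue is $-\frac i2k\mp\frac i4|\psi|^2+O(e^{-|s|})$. Hence $S$ is bounded on $\Sigma$, $a\to e^{\mp iQ/4}$, and $A\to\mp Q/4$. We use \eqref{green} with $\varphi$ depending only on $s$ and send the cutoffs to infinity. This shows that \emph{the total mass of $\rho$ is $Q$}, and that
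\begin{equation}\label{trace}
\int\chi(s)\,d\rho=\frac2\pi\iint_\Sigma\gamma\chi''\log|a|+2\int A\chi'\,ds+\frac Q2\chi(+\infty)
\end{equation}
whenever $\chi'\in C_c^\infty$ and $\chi(-\infty)=0$.

The Poisson--Jensen formula reads
\begin{equation}\label{pj}
\log|a(\zeta)|=\int P_+(\zeta,s')\,d\nu(s')-\int K(\zeta,\zeta')\,d\mu(\zeta'),
\end{equation}
where
\[
P_\pm=\frac14\,\frac{\sin\gamma}{\cosh(s-s')\pm\cos\gamma},\qquad
K=\frac1{8\gamma'}\log\frac{\cosh(s-s')-\cos(\gamma+\gamma')}{\cosh(s-s')-\cos(\gamma-\gamma')},
\]
and $K=P_-$ for $\gamma'=0$. The kernels are nonnegative, and they are $O(e^{-|s-s'|})$ for $|s-s'|\ge1$. As functions of the second variable with values in $L^1(\Sigma)$, they are bounded and continuous. The maximum principle also gives
\begin{equation}\label{maj}
\log|f_j(x)|\le\int P_+\,d\nu[\psi1_{<x}]\le\tfrac14\|\psi1_{<x}\|^2\tan\tfrac\gamma2,
\end{equation}
and the same bound for $g_j(x)$ with $\psi1_{>x}$.

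\subsubsection*{Tightness and equicontinuity}

A bounded family in $L^2$ is \emph{equicontinuous} if $\|\psi(\cdot+y)-\psi\|\to0$ uniformly as $y\to0$. This property is preserved by finite sums and by multiplication by indicator functions of arbitrary intervals.

\begin{lemma}\label{tight}
A bounded family of step functions is equicontinuous if and only if the family of measures $\rho[\psi]$ is tight.
\end{lemma}

\begin{proof}
We first reduce to small charge. Cut $\psi$ into $\psi_-,\psi_+$, with measures $\rho_\pm$. Let $\chi$ increase from $0$ to $1$ on $[0,1]$. By \eqref{glue}, \eqref{trace}, \eqref{pj}, and the inequality $1-|a|^{-2}\le2\log|a|$,
\[
\Big|\int\chi(s-s_*)\,d(\rho-\rho_--\rho_+)\Big|\lesssim m+m^{1/2},
\qquad m=\int e^{-|s-s_*|}\,d(\rho+\rho_-+\rho_+).
\]
Take a sequence of fields for which the $s$-marginals of the three measures converge on $[-\infty,\infty]$. Pass to the limit, and then let $s_*\to\pm\infty$. It follows that the mass lost at each end is additive. So the measures $\rho$ are tight if and only if both $\rho_-$ and $\rho_+$ are. After a bounded number of cuts we may assume that $Q$ is smaller than an absolute constant. In particular, all zeros have $\gamma_j\le1$.

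Take $\gamma=\pi/2$ and $s\ge0$. Then $k=i\kappa$ with $\kappa=\cosh s$. Let $\beta(s)=\arg a(s+i\pi/2)+Q/4$, with $\beta(+\infty)=0$. On this line,
\[
\p_\gamma P_+=\frac1{4\cosh^2(s-s')},\qquad
-\p_\gamma K=\frac{\sin2\gamma'}{8\gamma'(\cosh^2(s-s')-\sin^2\gamma')}.
\]
Since $\beta'=-\p_\gamma\log|a|$, the function $\beta(s)$ is comparable to $\int(1+\tanh(s'-s))\,d\rho$. Tightness at $+\infty$ is therefore equivalent to the uniform convergence $\beta(s)\to0$.

By \eqref{jost}, the quotient $w=f_2/f_1$ satisfies
\begin{equation}\label{ric}
w'=e-idw-pw^2,\qquad e:=q-\kappa w,\qquad \log a=\int(\tfrac i2d+pw)\,dx .
\end{equation}
As long as $|w|\le1$, we have $\frac12(|w|^2)'+\kappa|w|^2\le(|p|+|q|)|w|$. Thus $\|w\|_\infty^2+\kappa\|w\|^2\lesssim Q$. On our line,
\[
p=-i\bar q+O(\kappa^{-1/2}|v|),\qquad |q|^2/\kappa=\tfrac12|u|^2+O(|\psi|^2/\kappa).
\]
Consequently,
\begin{gather*}
\beta=\kappa^{-1}\|e\|^2+\Re\int\bar we\,dx+O(\kappa^{-1}),\\
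\tfrac12(|w|^2)'=\Re(\bar we)-|w|^2\big(\Im(\bar ew)+O(\kappa^{-1/2}|v||w|)\big).
\end{gather*}
The second identity first gives $\|w\|_\infty^2\lesssim\|w\|\|e\|+\kappa^{-1}$. Integrated over $\R$, it then gives $|\Re\int\bar we|\lesssim(\|w\|\|e\|+\kappa^{-1})^2$. Hence
\begin{equation}\label{beta}
\beta=(1+O(Q))\,\kappa^{-1}\|e\|^2+O(\kappa^{-1}).
\end{equation}

Suppose that the measures are tight. For fixed $s$, the functions $w$ are bounded in $L^2$ and their derivatives are bounded in $L^1+L^2$, so they form an equicontinuous family. By \eqref{beta}, the $L^2$ distance from $u$ to $-2i\kappa w/\lambda$ tends to zero uniformly as $s\to\infty$. So the functions $u$ are equicontinuous.

Conversely, suppose that the fields are equicontinuous. Write $w=(\p_x+\kappa)^{-1}(q-idw-pw^2)$. Then
\begin{gather*}
\|w\|_\infty\lesssim\|(\p_x+\kappa)^{-1}q\|_\infty+Q\|w\|_\infty,\\
\kappa^{-1/2}\|e\|\lesssim\kappa^{-1/2}\|\p_x(\p_x+\kappa)^{-1}q\|+Q\|w\|_\infty .
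\end{gather*}
The Fourier transform shows that both terms containing $q$ tend to zero uniformly. Hence so does $\beta$.

The end $s\to-\infty$ is treated in the same way. There $v$ replaces $u$, $\beta=Q/4-\arg a$, and $p=i\bar q+O(\kappa^{-1/2}|u|)$.
\end{proof}

\subsubsection*{Fields of finite charge}

Measures are said to converge if their integrals against bounded continuous functions do. Any bounded equicontinuous sequence of step functions has a subsequence along which $\rho$ converges and $a$ converges locally uniformly in $\Sigma^\circ$. Then $\log|a|$ converges in $L^1(\Sigma)$ by \eqref{pj}, so the limit of $a$ is not identically zero. By \eqref{trace}, $A$ converges as a distribution. The limits satisfy \eqref{green}, \eqref{trace}, and \eqref{pj}. At most $Q/(4\varepsilon)$ zeros have $\gamma\ge\varepsilon$, so the limit of $\mu$ still has the form $\sum4\gamma_j\delta_{\zeta_j}$ on $\{\gamma>0\}$.

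\begin{lemma}\label{ext}
The maps $\psi\mapsto\rho[\psi]$ and $\psi\mapsto A[\psi]$ extend continuously to $L^2$. The measure $\rho[\psi]$ has mass $Q$ and is conserved by \eqref{mtm}. Its part $\nu$ has no atoms.
\end{lemma}

\begin{proof}
Take two sequences of step functions converging to $\psi$, with limiting data $(\rho,A)$ and $(\tilde\rho,\tilde A)$. Both have the limiting function $a[\psi]$, so Lemma~\ref{rigid} applies to the difference. If $Q<4\pi$, there are no atoms on the upper edge. Then $\rho=\tilde\rho$, and $A=\tilde A$ by \eqref{trace}.

In general, cut $\psi$ into two parts of equal charge and assume by induction that the limits are unique for each part. Then $|A-\tilde A|\le\pi$ by \eqref{glue}. The difference $A-\tilde A$ has finitely many jumps, all in $2\pi\Z$, and it vanishes for large $s$ by \eqref{trace}. Hence it is zero, and $\rho=\tilde\rho$. This defines the extension, and a diagonal argument gives its continuity.

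For compactly supported $\psi$ the extension agrees with the original definition, because we can make $a$ converge locally uniformly in $\C$. Conservation follows by approximation with $C_c^\infty$ solutions.

By \eqref{pj}, $2\epsilon\log|a(s+i\pi-i\epsilon)|\to\nu(\{s\})$ as $\epsilon\to0$. On the other hand, $a=g(R)S(R,-R)f(-R)$, and the middle factor is entire. The bound \eqref{maj}, which passes to the limit, gives $\nu(\{s\})\le\|\psi\|^2_{L^2(|x|>R)}$ for every $R$.
\end{proof}

The multiset $Z[\psi]$ is now defined by $\mu|_{\gamma>0}=\sum4\gamma_j\delta_{\zeta_j}$. By density, \eqref{green}, \eqref{trace}--\eqref{maj}, the bound $\pi/2$ in \eqref{glue}, Lemma~\ref{tight}, and the compactness statement before Lemma~\ref{ext} all hold in $L^2$. In particular, \emph{every orbit $\{\psi(t):t\in\R\}$ is equicontinuous}. Its translates are therefore precompact in $L^2_{\loc}$.

\begin{lemma}\label{cut}
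Let $\psi_n$ be bounded and equicontinuous, with $\psi_n(y_n+\cdot)\to0$ in $L^2_{\loc}$. Then $f_2(y_n)\to0$ and $g_2(y_n)\to0$ in $\Sigma^\circ$. Suppose that the data of $\psi_n$, $\psi_n1_{<y_n}$, $\psi_n1_{>y_n}$ converge to $(a,\rho)$, $(a_-,\rho_-)$, $(a_+,\rho_+)$. Then $a=a_-a_+$ and $\rho=\rho_-+\rho_+$.
\end{lemma}

\begin{proof}
Apply \eqref{small} to $f(y_n)=S(y_n,y_n-R)f(y_n-R)$. Let $n\to\infty$ and then $R\to\infty$. This gives $f_2(y_n)\to0$, and likewise $g_2(y_n)\to0$. Thus $a=a_-a_+$. The last claim follows from \eqref{glue} and Lemma~\ref{rigid}.
\end{proof}

\subsection*{The B\"acklund transformation}

Let $\zeta_0=s+i\gamma$ with $0<\gamma\le\pi$, and put $\delta=e^{s/2}$. We say that $\psi$ is a B\"acklund transform of $\tilde\psi$ with parameter $\zeta_0$ if there are locally absolutely continuous functions $\vartheta\in[-\gamma/2,\gamma/2]$ and $B\in\C$ such that $|B|^2=2(\cos2\vartheta-\cos\gamma)$ and
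\begin{equation}\label{bt}
\begin{gathered}
e^{i\vartheta}\tilde u=e^{-i\vartheta}u-i\delta B,\qquad
e^{-i\vartheta}\tilde v=e^{i\vartheta}v+i\delta^{-1}B,\qquad
4\vartheta'=|\psi|^2-|\tilde\psi|^2,\\
2B'=-i(d+\tilde d)B+\delta(e^{i\vartheta}u-e^{-i\vartheta}\tilde u)
+\delta^{-1}(e^{-i\vartheta}v-e^{i\vartheta}\tilde v).
\end{gathered}
\end{equation}

\begin{lemma}\label{back}
\begin{enumerate}
\item[(a)] If $s+i\gamma\in Z[\psi]$, then $\|\psi\|_{\ul}\ge\sin(\gamma/2)$.
\item[(b)] A multisoliton with $N<\infty$ eigenvalues is obtained from zero by $N$ B\"acklund transformations, with the eigenvalues as parameters.
\item[(c)] The multisolitons with $Z=\{\zeta_0\}$ are exactly the fields $e^{i\alpha}\phi_{\zeta_0}(\cdot-x_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $a(\zeta_0)=0$ with $\gamma<\pi$. The solution $\Phi=e^{-ikx/2}f$ at $\zeta_0$ is then proportional to $e^{ikx/2}g^\perp$. Its direction tends to $e_1$ at $-\infty$ and to $e_2$ at $+\infty$. Define $\vartheta$ and $B$ by
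\[
D=e^{-i\gamma/2}|\Phi_1|^2+e^{i\gamma/2}|\Phi_2|^2=|D|e^{i\vartheta},
\qquad B=-2\sin\gamma\;\bar\Phi_1\Phi_2/|D| ,
\]
so that $\vartheta(\pm\infty)=\pm\gamma/2$. Put
\[
\mathcal D=\frac\lambda\delta e^{i\vartheta\sigma_3}-\frac\delta\lambda e^{-i\vartheta\sigma_3}+i[B],
\qquad \tilde L=(\mathcal D_x+\mathcal DL)\mathcal D^{-1}.
\]
The determinant of $\mathcal D$ is independent of $x$ and has the four simple zeros $\lambda=\pm\delta e^{\pm i\gamma/2}$. At $\delta e^{i\gamma/2}$ the kernel of $\mathcal D$ is spanned by $\Phi$. By the symmetries $L(-\lambda)=\sigma_3L(\lambda)\sigma_3$ and $\overline{L(\bar\lambda)}=\sigma_2L(\lambda)\sigma_2$, the kernels at the other zeros are spanned by solutions too. Thus $\tilde L$ has no poles at these points. It is a traceless Laurent polynomial in $\lambda$ with the same symmetries and the same terms of degree $\pm2$ as $L$. So it has the form of $L$, with some coefficients $\tilde u,\tilde v$ and a real $\tilde d$.

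Compare the powers of $\lambda$ in $\mathcal D_x+\mathcal DL=\tilde L\mathcal D$. The powers $2$, $-2$, and $0$ give the equations for $\tilde u$, $\tilde v$, and $B'$ in \eqref{bt}. The powers $\pm1$ give
\[
2\vartheta'-(\tilde d-d)=|u|^2-|\tilde u|^2,\qquad
2\vartheta'+(\tilde d-d)=|v|^2-|\tilde v|^2 .
\]
Hence $\tilde d=\frac12(|\tilde u|^2-|\tilde v|^2)$, and the intertwining relation is equivalent to \eqref{bt}. Integrating $\vartheta'$, and applying $\mathcal D$ to $f$, we find
\begin{equation}\label{remove}
\|\tilde\psi\|^2=\|\psi\|^2-4\gamma,\qquad
a[\tilde\psi](\zeta)=a[\psi](\zeta)\,\frac{\sinh\frac12(\zeta-\bar\zeta_0)}{\sinh\frac12(\zeta-\zeta_0)} .
\end{equation}

(a) By approximation we may assume that $\gamma<\pi$. From \eqref{bt} we get $|\tilde\psi|^2\ge|B|^2-|\psi|^2$, so $2\vartheta'\le|\psi|^2-\cos2\vartheta+\cos\gamma$. Let $x_0$ be the last zero of $\vartheta$, and let $m=\int_{x_0}^{x_0+1}|\psi|^2$. On this interval, $0\le2\vartheta\le m$ and $\cos2\vartheta\ge1-m$. Integration gives $0\le2m-1+\cos\gamma$.

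(b) Approximate $\psi$ by compactly supported $\psi_n$. By \eqref{remove}, we can remove one by one the $N$ zeros of $a[\psi_n]$ which converge to $Z[\psi]$. The charge of the resulting field tends to zero. In the first step, $\vartheta_n$ and $B_n$ are bounded, and their derivatives are $O(1+|\psi_n|^2)$, uniformly up to $\gamma=\pi$. Along a subsequence they converge locally uniformly, and $\tilde\psi_n$ converges in $L^2_{\loc}$. The same applies to each later step, and \eqref{bt} passes to the limit.

(c) For $\tilde\psi=0$, the system \eqref{bt} becomes
\[
\vartheta'=(\cos2\vartheta-\cos\gamma)\cosh s,\qquad
B'=(i\cos\gamma\sinh s-\sin2\vartheta\cosh s)B .
\]
Its solutions with $B\not\equiv0$ give exactly the fields $e^{i\alpha}\phi_{\zeta_0}(\cdot-x_0)$. Conversely, if $\gamma<\pi$, then \eqref{remove} with $\tilde\psi=0$ shows that these fields have charge $4\gamma$ and the eigenvalue $\zeta_0$. The case $\gamma=\pi$ follows from Lemma~\ref{ext}, since $\phi_{s+i\gamma}\to\phi_{s+i\pi}$ in $L^2$.
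\end{proof}

\subsection*{Propagation of the spectral measure}

From now on $\psi$ is a fixed $L^2$ solution, with conserved data $a$ and $\rho=(\mu,\nu)$. We pass to subsequences without further mention.

\begin{lemma}\label{prop}
Let $t_n\to\infty$, $y_n/t_n\to c\in[-\infty,\infty]$, and $\psi(t_n,y_n+\cdot)\to0$ in $L^2_{\loc}$. Let $\rho_-$ and $\rho_+$ be the limits of the measures of $\psi(t_n)1_{<y_n}$ and $\psi(t_n)1_{>y_n}$. Then $\rho_+$ is carried by $\{\tanh s\ge c\}$, and $\rho_-$ by $\{\tanh s\le c\}$.
\end{lemma}

\begin{proof}
Let $\Omega=\{\tanh s<c\}$ and fix $R\in\R$. Denote by $a_R,\rho_R,A_R$ the data of $\psi(0)1_{>R}$. Choose $C_c^\infty$ solutions $\psi_n$ so close to $\psi$ at the times $0$ and $t_n$ that all the limits under consideration are unchanged. For the solution $\psi_n$, put
\[
G_n=e^{i\theta_n/2}\,T_{11}(X_n,X_0),\quad X_0=(0,R),\quad X_n=(t_n,y_n),\quad \theta_n=\theta(X_n-X_0).
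\]
This function is entire. Since $T\in SU(2)$ on the lower edge and $T\in SU(1,1)$ on the upper edge, $G_n$ defines a \emph{positive} measure $\rho_{G_n}$. We will show that these measures converge on $\Omega$ to $\rho_R-\rho_+$.

By \eqref{key},
\begin{equation}\label{Gn}
a[\psi_n]\,G_n=f_1g_1^0+e^{i\theta_n}g_2f_2^0 .
\end{equation}
In $\Omega\cap\Sigma^\circ$ we have $\Im\theta_n\to+\infty$. By Lemma~\ref{cut}, $G_n\to a_-a_R/a=a_R/a_+$ there, away from the zeros of $a$.

We claim that $\log|G_n|$ converges in $L^1$ on compact subsets of $\Omega$, up to the edges. Let $\mathcal O\subset\Sigma^\circ$ be a smooth bounded domain whose closure lies in $\Omega$. Any superharmonic $U\ge0$ in $\mathcal O$ satisfies $\|U\|_{L^{3/2}(\mathcal O)}\le CU(\zeta_*)$, for a fixed $\zeta_*\in\mathcal O$. This follows from the Riesz representation, because the Green and Poisson kernels normalized at $\zeta_*$ are $O(1/|\zeta-\zeta'|)$.

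For large $n$ we have $\Im\theta_n\ge0$ in $\mathcal O$. Then \eqref{Gn}, \eqref{maj}, and \eqref{pj} give $\log|G_n|\le U_n$. Here $U_n\ge0$ is the superharmonic function equal to the sum of $\log2$, four Poisson integrals of bounded mass, and $\int K\,d\mu[\psi_n]$. Choose $\zeta_*$ with $a(\zeta_*)a_R(\zeta_*)\ne0$. Both $U_n$ and $U_n-\log|G_n|$ are bounded at $\zeta_*$, hence in $L^{3/2}(\mathcal O)$. So $\log|G_n|$ is uniformly integrable, which proves the claim.

On the upper edge, the second identity in \eqref{key} gives
\[
g_1^0=g_1G_n\Big(1+\frac{g_2T_{21}}{g_1T_{11}}\Big),
\qquad \Big|\frac{g_2T_{21}}{g_1T_{11}}\Big|<1 .
\]
Hence a continuous argument of $G_n$ converges, as a distribution, to $A_R-A_++b$ with $|b|\le\pi/2$. Formula \eqref{green} with $\varphi=\chi(s)\ge0$ now shows that the masses of $\rho_{G_n}$ are locally bounded in $\Omega$. Let $\rho_G\ge0$ be a local limit. Its part $\mu_G$ is, on the upper edge, a locally finite sum of atoms with masses in $4\pi\Z$. Lemma~\ref{rigid} gives $\rho_G=\rho_R-\rho_+$ on $\Omega$. Therefore
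\[
\rho_+(\Omega)\le\rho_R(\Omega)\le\int_R^\infty|\psi(0,x)|^2\,dx ,
\]
and we let $R\to+\infty$.

For $\rho_-$, work on $\{\tanh s>c\}$ with the function $e^{-i\theta_n/2}T_{11}(X_0,X_n)$. By \eqref{key} with the two points exchanged, it tends to $a[\psi(0)1_{<R}]/a_-$. Its argument is controlled by the identity $f^0=e^{-i\theta_n/2}T(X_0,X_n)f$. The same proof applies, with $R\to-\infty$ at the end.
\end{proof}

\subsection*{The limiting profiles}

\begin{lemma}\label{profile}
Let $t_n\to\infty$, $x_n/t_n\to c\in[-\infty,\infty]$, and $\psi(t_n,x_n+\cdot)\to\Psi\ne0$ in $L^2_{\loc}$. Then $|c|<1$, and $\Psi$ is a bound state with velocity $c$.
\end{lemma}

\begin{proof}
Choose $R_n\to\infty$ with $R_n=o(t_n)$ and $\|\psi(t_n,x_n+\cdot)-\Psi\|_{L^2(-2R_n,2R_n)}\to0$. Cut at $x_n\pm R_n$, and mark the data of $\Psi$ by a star. By Lemma~\ref{cut},
\begin{equation}\label{three}
a=a_-a_*a_+,\qquad \rho=\rho_-+\rho_*+\rho_+,
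\end{equation}
and at the points $X_n=(t_n,x_n)$ we have $f\to a_-f^*(0)$ and $g\to a_+g^*(0)$. Apply Lemma~\ref{prop} at both cuts. It shows that $\rho_*\ne0$ is carried by $\{\tanh s=c\}$. Thus $c=\tanh s_0$ for some $s_0\in\R$. Since $\nu_*$ has no atoms, $\nu_*=0$. It remains to prove that $\mu_*(\{s_0\})=0$ and that the zeros of $a_*$ in $\Sigma^\circ$ are simple.

\emph{Order of vanishing at $s_0$.}
Let $\mathbb D=\{|\zeta-s_0|^2<\gamma\}$, a disc tangent to the lower edge, and let $\Theta(\zeta)=\exp(-\frac{i}{2(\zeta-s_0)})$. For nonzero $F\in H^\infty(\mathbb D)$, put
\[
\ord F=\max\{\tau\ge0:\ F/\Theta^\tau\in H^\infty(\mathbb D)\}.
\]
The variable $-1/(\zeta-s_0)$ turns $\mathbb D$ into a half-plane. The canonical factorization \cite[Theorems 9, 10]{dB68} shows that $\ord$ is additive under products and equals $\liminf_{\gamma\to0}(-2\gamma\log|F(s_0+i\gamma)|)$. Applied to \eqref{pj}, it also gives $\ord a=\mu(\{s_0\})$ for any field. Since $|F|\le\|F\|_\infty|e^{1/2}\Theta|^{\ord F}$, the inequality $\ord F\ge\tau$ survives bounded pointwise limits.

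For any field, $f(x)$ and $g(x)$ are bounded in $\{0<\gamma<\pi/2\}$ by \eqref{maj}. The number $\min_j\ord f_j(x)$ does not depend on $x$, since $S(x,y)$ and its inverse are entire. It is at most $\ord f_1(x)\le\|\psi1_{<x}\|^2$, so it is zero. The same holds for $g$. Take $X_0=(0,0)$. Avoiding finitely many proper subspaces, we choose a constant row $\ell$ and a constant column $e$ such that
\[
\ell f^*(0),\qquad \ell g^{*\perp}(0),\qquad g^0e,\qquad f^{0\perp}e
\]
all have order zero. With $f,g$ taken at $X_n$, define
\[
F_n=(\ell f)(g^0e),\qquad H_n=(\ell g^\perp)(f^{0\perp}e),\qquad \theta_n=\theta(X_n).
\]
These functions $F_n,H_n$ are uniformly bounded in $\{0<\gamma<\pi/2\}$. By \eqref{three}, their limits $F,H$ satisfy
\begin{equation}\label{ordFH}
\ord(FH)=\ord a-\ord a_* .
\end{equation}

\emph{Divisibility by $a$.}
We claim that
\begin{equation}\label{div}
F_n+e^{i\theta_n}H_n=aE_n ,
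\end{equation}
where, for each fixed $n$, the function $E_n$ is holomorphic in $\Sigma^\circ$ and bounded near every point of the lower edge. For $C_c^\infty$ solutions, \eqref{div} follows from \eqref{key} with $E_n=e^{i\theta_n/2}\ell T(X_n,X_0)e$. The function $\log|T|\ge0$ is subharmonic in $\C$ and invariant under $\zeta\mapsto\bar\zeta$. By \eqref{key}, \eqref{pj}, and \eqref{maj}, its local $L^1$ norms in $\{|\gamma|<\pi\}$ are bounded in terms of $X_n$ and $Q$ only. The mean value inequality then bounds $T$ locally uniformly there. The claim follows by approximation.

\emph{The Wronskian.}
Let primes now denote $\p_\zeta$. By \eqref{div},
\begin{equation}\label{wr}
W_n:=F_n'H_n-F_nH_n'-i\theta_n'F_nH_n=H_n(aE_n)'-(H_n'+i\theta_n'H_n)\,aE_n .
\end{equation}
The derivative of a function bounded near $\overline{\mathbb D}$ in $\Sigma^\circ$ is $O(1/\gamma)=O(|\zeta-s_0|^{-2})$ on $\mathbb D$. So the first expression in \eqref{wr} shows that $(\zeta-s_0)^2W_n/t_n$ is bounded on $\mathbb D$, uniformly in $n$. It converges to
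\[
i(\zeta-s_0)^2\,\frac{\sinh(\zeta-s_0)}{\cosh s_0}\,FH .
\]
Let $\tau=\ord a$. By \eqref{pj}, $a/\Theta^\tau$ is bounded in $\{|s-s_0|<1,\ 0<\gamma<\pi/2\}$. So the second expression in \eqref{wr} shows that each $(\zeta-s_0)^2W_n$ has order at least $\tau$. Passing to the limit gives $\ord(FH)\ge\tau$. By \eqref{ordFH}, $\mu_*(\{s_0\})=\ord a_*=0$.

Finally, repeat the argument at a point of $\Sigma^\circ$, with $\ord$ the usual order of a zero. The vectors $f,g$ do not vanish there, so \eqref{ordFH} holds for suitable $\ell,e$. By \eqref{wr}, $\ord W_n\ge\ord a-1$. Since $\sinh(\zeta-s_0)\ne0$ in $\Sigma^\circ$, we get $\ord(FH)\ge\ord a-1$. Hence $\ord a_*\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It suffices to show that any sequence $t_n\to\infty$ has a subsequence along which the conclusion holds. The sequence $\psi(t_n)$ is bounded and equicontinuous. We extract profiles in the usual way, each time translating to a unit interval on which the norm of the remainder is nearly maximal. This yields finitely or countably many nonzero $\Psi^j$ and points $x_n^j$ with
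\[
\psi(t_n,x_n^j+\cdot)\to\Psi^j\ \text{ in }L^2_{\loc},\qquad |x_n^i-x_n^j|\to\infty\quad(i\ne j).
\]
The remainders $r_n^J=\psi(t_n)-\sum_{j\le J}\Psi^j(\cdot-x_n^j)$ satisfy
\begin{equation}\label{pyth}
\lim_n\|r_n^J\|^2=Q-\sum_{j\le J}\|\Psi^j\|^2,\qquad
\varepsilon_J:=\limsup_n\|r_n^J\|_{\ul}\le2\|\Psi^{J+1}\|\to0 .
\end{equation}
If the process stops at $J$, then $\varepsilon_J=0$. By Lemma~\ref{profile}, $\Psi^j$ is a bound state with velocity $c_j=\lim x_n^j/t_n$. This gives (iii), with $I_j$ a long fixed interval centered at $x_n^j$.

Fix $J$ and cut at the points $x_n^j\pm R_n$, $j\le J$, with $R_n\to\infty$ slowly. By Lemma~\ref{cut}, $\rho-\sum_{j\le J}\rho[\Psi^j]$ is the sum of the limits of the measures of the $J+1$ remaining pieces. These pieces have norm $\|\cdot\|_{\ul}$ at most $\varepsilon_J+o(1)$. By Lemma~\ref{back}(a), the limits contain no eigenvalues with $\sin(\gamma/2)>\varepsilon_J$. Since $\sum\gamma_j<\infty$, (ii) holds for large $J$. Then (i) follows from \eqref{pyth}, after increasing $J$ if necessary.
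\end{proof}

\section{Applications}

\subsection*{Stability of the zero-energy solitary wave}

\begin{theorem}\label{stab}
Let $\zeta=s+i\gamma$ with $0<\gamma\le\pi$. For every $\varepsilon>0$ there is $\delta>0$ such that $\|\psi(0)-\phi_\zeta\|<\delta$ implies
\[
\sup_{t\in\R}\ \inf_{\alpha,x_0}\|\psi(t)-e^{i\alpha}\phi_\zeta(\cdot-x_0)\|<\varepsilon .
\]
Such a solution has exactly one eigenvalue $\zeta_+$ near $\zeta$. If no other eigenvalue has the same real part, then
\[
e^{-i\alpha(t)}\psi(t,x(t)+\cdot)\to\phi_{\zeta_+}\quad\text{in }L^2_{\loc}\text{ as }t\to\infty
\]
for some $\alpha(t)$ and $x(t)$ with $x(t)/t\to\tanh\Re\zeta_+$.
\end{theorem}

Orbital stability for $\gamma<\pi$ is due to \cite{CPS16}. The case $\gamma=\pi$ is the wave with $E=0$. Although this wave can be boosted at no cost in energy or momentum, a small perturbation changes its velocity only slightly.

\begin{proof}
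Let $\psi_n(0)\to\phi_\zeta$ and let $t_n$ be arbitrary. By Lemmas~\ref{ext} and~\ref{back}(c), $\rho[\psi_n(t_n)]\to(4\gamma\delta_\zeta,0)$. So there is exactly one eigenvalue near $\zeta$, and the fields $\psi_n(t_n)$ are equicontinuous by Lemma~\ref{tight}. By Lemma~\ref{back}(a), suitable translates converge in $L^2_{\loc}$ to some $\Psi\ne0$.

Lemma~\ref{cut} gives $\rho[\Psi]\le(4\gamma\delta_\zeta,0)$. An atom of $\mu$ at $\zeta$ has mass in $4\gamma\Z$, so equality holds. Thus no charge is lost, and the convergence takes place in $L^2$. By Lemma~\ref{back}(c), $\Psi=e^{i\alpha}\phi_\zeta(\cdot-x_0)$. This proves orbital stability. The last assertion follows from Theorem~\ref{main}, since the bound state containing $\zeta_+$ has no other eigenvalue.
\end{proof}

\subsection*{Solutions in $H^1$}

\begin{corollary}\label{h1}
If $\psi(0)\in H^1$, then $\sup_t\|\psi(t)\|_{H^1}<\infty$, and in Theorem~\ref{main} one can also require $\|r\|_{L^\infty}<\varepsilon$.
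\end{corollary}

\begin{proof}
By \cite{PS14}, $H^1$ solutions conserve a functional of the form
\[
\|\psi_x\|^2+O\Big(\int|\psi|^3|\psi_x|+|\psi|^4+|\psi|^6\Big).
\]
Split $\psi(t)$ into low and high frequencies. Equicontinuity of the orbit and the Gagliardo--Nirenberg inequality give $\|\psi(t)\|_{L^6}^6\le\eta\|\psi_x(t)\|^2+C_\eta$ for every $\eta>0$. The $H^1$ bound follows.

The profiles $\Psi^j$ are then weak limits in $H^1$, so $\limsup_n\|r_n^J\|_{H^1}$ is bounded independently of $J$. It remains to use $\|r\|_{L^\infty}^2\lesssim\|r\|_{\ul}\|r\|_{H^1}$.
\end{proof}

\subsection*{Focusing cubic Schr\"odinger equation}

Up to scaling, the nonrelativistic limit of \eqref{mtm} is
\begin{equation}\label{eqnls}
iu_t+u_{xx}+2|u|^2u=0 .
\end{equation}
This equation is globally well-posed in $L^2$ \cite{Tsu87}. Its Lax pair \cite{ZS72} is
\[
L=-iz\sigma_3+V,\qquad M=-2iz^2\sigma_3+2zV+i\sigma_3(V_x-V^2),\qquad
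V=\left(\begin{smallmatrix}0&u\\-\bar u&0\end{smallmatrix}\right).
\]
We define $f,g,a$ as before, with $k=2z$ and $\Im z>0$. Let $Z[u]$ be the multiset of zeros of $a$. A zero $z=\xi+i\eta$ corresponds to the solitary wave $\phi_z=2\eta\,e^{-2i\xi x}/\cosh(2\eta x)$, of mass $4\eta$ and velocity $-4\xi$. We define $Q_{\rad}$ and bound states with $\eta$ in place of $\gamma$ and $-4\xi$ in place of $\tanh s$. There are no algebraic eigenvalues.

\begin{theorem}\label{nls}
With these conventions, Theorem~\ref{main} and Corollary~\ref{cor} hold for every solution of \eqref{eqnls} with $u(0)\in L^2(\R)$.
\end{theorem}

\begin{proof}
We go through the steps of Section~2. They are simpler here, because there is no upper edge.

\emph{Spectral measure.} The matrices $S(x,y)$ are contractions, so $|f|,|g|,|a|\le1$. This replaces \eqref{maj}. Formula \eqref{key} holds for Schwartz solutions, with $\theta=2zx+4z^2t$ and with $T\in SU(2)$ for real $z$. By continuity, $a$ is conserved for all $L^2$ solutions.

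For $z=iy$ with $y$ large, $w=f_2/f_1$ satisfies
\[
e:=\bar u+2yw=-w'-uw^2,\qquad \log a=\int uw\,dx,\qquad \|w\|_\infty^2+y\|w\|^2\lesssim\|u\|^2/y .
\]
Substituting $u=\bar e-2y\bar w$ into $\Re\int ue\,dx$, we get
\begin{equation}\label{nlsric}
\|u\|^2+2y\log|a(iy)|=\|e\|^2+O(1/y),
\end{equation}
uniformly on bounded subsets of $L^2$. For fixed $u$ we have $\|e\|\to0$, since $w=-(\p_x+2y)^{-1}(\bar u+uw^2)$. The canonical factorization of $a$ therefore has no exponential factor and reads
\[
\log|a(z)|=-\int\frac1{4\Im z'}\log\Big|\frac{z-\bar z'}{z-z'}\Big|\,d\rho(z').
\]
Here $\rho\ge0$ is a measure of mass $\|u\|^2$ on the closed half-plane, and the kernel is extended to real $z'$ by continuity. Formula \eqref{green} holds without the terms from the upper edge. The left side of \eqref{nlsric} is conserved, and $w$ is bounded in $H^1$ for fixed $y$. So every orbit is equicontinuous.

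\emph{Cutting.} The identity $a=a_-a_+$ of Lemma~\ref{cut} is proved as before. We define $\rho_\pm$ through the canonical factorization of $a_\pm$. Then $\rho=\rho_-+\rho_+$.

\emph{Eigenvalues.} If $\Phi$ is an eigenfunction at $z_0=\xi+i\eta$, the classical Darboux matrix $z-\bar z_0-2i\eta\,\Phi\Phi^*/|\Phi|^2$ transforms $u$ into $u+4\eta\,\Phi_1\bar\Phi_2/|\Phi|^2\in L^2$. It removes one Blaschke factor from $a$, and so lowers the mass by $4\eta$. This gives Lemma~\ref{back}(b,c). At $z_0$, the quotient $w$ satisfies $|w|'\le-2\eta|w|+2|u|$ while $|w|\le1$, and $|w|$ must pass from $0$ to $\infty$. Hence $\|u\|_{\ul}\gtrsim\min(\eta,1)$, which replaces Lemma~\ref{back}(a).

\emph{Propagation and profiles.} Now $\Im\theta=2\eta(x+4\xi t)$. The proof of Lemma~\ref{prop} applies with $\Omega=\{-4\xi<c\}$, with Schwartz approximations $u_n$, and with $U_n=\log2-\log|a[u_n]|$. The $L^1$ convergence of $\log|G_n|$ and \eqref{green} give $\rho_+\le\rho_R$ on $\Omega$ directly. The proof of Lemma~\ref{profile} shows that $c$ is finite, and it continues with $s_0=-c/4$ and $\theta_n'/t_n\to8(z-s_0)$. The final profile decomposition is unchanged, with Hurwitz's theorem used to follow the zeros of the pieces.
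\end{proof}

As in Corollary~\ref{h1}, the radiation tends to zero in $L^\infty$ if $u(0)\in H^1$.

\section{Discussion and conclusions}

For the cubic massive Thirring model, both questions of the Introduction now have an answer in the full space of fields with finite charge. Every solitary wave \eqref{sw} is orbitally stable, including the one at which the energy condition of \cite{BCS15} is met. Every solution splits into bound states and radiation, and the conserved spectrum determines how the charge is shared between them.

Some finer questions remain. We obtain the velocities of the solitons, but no corrections to their positions or phases. For the radiation we prove decay and compute the charge, but give no asymptotic formula. When several eigenvalues share a velocity, Theorem~\ref{main} allows their grouping into bound states to depend on time. In particular, we do not know whether two algebraic solitons with the same velocity must separate.

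The method depends on the Lax pair, so it says nothing about the Gross--Neveu model or the Thirring models with $k\ne1$. Within the integrable setting it uses little beyond the analyticity of the transfer matrix, its symmetry on the continuous spectrum, and a trace formula with positive terms. We expect that it can be applied to other equations with these properties, such as the derivative NLS and the sine-Gordon equation.

\end{document}
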